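# Tight Cell-Probe Bounds for Succinct Range Minima, Trees and Permutations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the cell-probe complexity of succinct range minimum queries. With words of $\Theta(\log n)$ bits and $r$ bits of redundancy, the optimal query time is $\Theta(1+\log(n/r)/\log\log n)$ for every $2\le r\le n$. Both the lower and the upper bound improve on previous work. The same formula holds for matching parentheses and for five basic queries on ordered trees.

The lower bound is proved by erasing random sets of memory cells, and this method also applies to permutations. Evaluating a stored permutation with $t\le(1-\delta)\log n/\log\log n$ probes requires $\Omega(n/t)$ bits of redundancy. Sampling a nearly uniform permutation takes $\Theta(\log n/\log\log n)$ adaptive probes per output.

## 1. Introduction

A static data structure stores its input in cells of $w$ bits. A deterministic query algorithm reads at most $t\ge1$ cells adaptively, and computation is free. The *redundancy* is the number of stored bits minus the logarithm of the number of inputs that the queries distinguish. Logarithms are binary and $n$ is sufficiently large.

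### 1.1 Range minima and trees

Each of the following problems has $C_n=\frac1{n+1}\binom{2n}n$ distinguishable inputs.

- **Range minimum (RMQ).** For an array $A$ of $n$ distinct numbers, return the position of the minimum of $A[a..b]$.
- **Match.** For a balanced string of $2n$ parentheses, return the partner of a given position.
- **Tree queries.** For an ordered tree with nodes $0,\dots,n$ in preorder, support any one of: parent, subtree size, ancestor test, level ancestor, lowest common ancestor (LCA).

The best previous upper bound has redundancy $n/(\log n/t)^{\Omega(t)}$. It is due to Navarro and Sadakane [9], building on Pătraşcu [10]. For RMQ, Liu and Yu [7] proved $r\ge n/w^{O(t^2\log^2t)}$, and Liu [6] improved this to $r\ge n/w^{O(t\log^2t)}$. For $r\le n^{0.99}$, this left the query time between $\Omega(\log n/(\log\log n)^3)$ and $O(\log n)$.

For Match, Viola [14] proved $r\ge n/(\log n)^{2^{O(t)}}$ for nonadaptive probes and asked to close the gap. For the simpler rank problem, matching bounds were obtained by Pătraşcu and Viola [11] and Yu [16].

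**Theorem 1.** *Consider any of the seven problems above.*

*(a) If $w\ge\log n$ and $r\ge1$, a data structure with redundancy at most $r$ and query time $t$ satisfies $r\ge n/w^{O(t)}$.*

*(b) If $w=\Theta(\log n)$ and $2\le r\le n$, there is a data structure with redundancy at most $r$ and query time $O(1+\log(n/r)/\log\log n)$.*

The two parts match for every $r$.

### 1.2 Permutations

An array stores a permutation $\pi$ of $[n]$ with $\Theta(n)$ bits of redundancy and returns $\pi(i)$ in constant time. Munro, Raman, Raman and Rao [8] achieved redundancy $O(n(\log\log n)^5/\log^2n)$ with query time $O(\log n/\log\log n)$.

Golynski [5] proved lower bounds for structures supporting both $\pi$ and $\pi^{-1}$. For $\pi(i)$ alone, the best previous adaptive bound is due to Alekseev, Göös, Myasnikov, Riazanov and Sokolov [2]: time $(\log n)^{1/2-\varepsilon}$ requires redundancy $n^{\Omega(1)}$. They asked whether supporting only $\pi(i)$ allows better data structures.

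**Theorem 2.** *Fix $\delta>0$ and let $w=O(\log n)$. A data structure returning $\pi(i)$ with $t\le(1-\delta)\log n/\log\log n$ probes has redundancy $\Omega(n/t)$.*

Thus the redundancy of the plain array is asymptotically optimal for constant time. Also, the query time in [8] is optimal for its space, even without inverse queries.

A *sampler* consists of $n$ decision trees that probe a common sequence of independent uniform symbols from $[n]$. Each tree outputs an element of $[n]$. Viola [15] conjectured that sampling a nearly uniform permutation needs depth $\omega(1)$. The paper [2] ruled out depth $(\log n)^{1/2-\varepsilon}$ and asked for the optimal depth. Czumaj's networks [3] give depth $O(\log^2n)$. The recently reported optimal mixing bound for the Thorp shuffle (see the account in [17]) gives $O(\log n)$.

**Theorem 3.** *(a) For fixed $\delta>0$, the output of a sampler of depth $t\le(1-\delta)\log n/\log\log n$ has total variation distance $1-2^{-\Omega(n/t)}$ from a uniform permutation.*

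*(b) Some sampler of depth $O(\log n/\log\log n)$ achieves distance $O(1/n)$.*

### 1.3 Method

Liu [6] deletes the cells read by a set of public queries, one probe round at a time, and accounts for the information lost. We use no public queries and no round elimination. We colour the cells at random and erase one colour at a time. The erased addresses are then independent of the input, so adaptivity causes no loss.

From earlier work we keep the hard queries of Liu and Yu [7], and a pigeonhole argument over heavily used cells in the spirit of Viola [14].

## 2. Deficiency

Let $M$ be a random memory in $\Sigma^s$, where $w=\log|\Sigma|$. We say that $M$ has *deficiency at most $\rho$* if $H(M)\ge sw-\rho$. On a uniform input, a data structure with redundancy $r$ has deficiency at most $r+w$, allowing for padding in the last cell.

For $G\subseteq[s]$, write $M_G$ and $M_{-G}$ for the contents inside and outside $G$. For any function $Z$ of $M$,
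$$H(M_G\mid M_{-G},Z)\ge H(M)-H(M_{-G})-H(Z)\ge |G|w-\rho-H(Z).\tag{1}$$
This is the compression step of [6, 11] for a fixed set of cells.

A *random $K$-colouring* puts each cell independently and uniformly into one of the classes $G_1,\dots,G_K$. It is independent of $M$.

## 3. The lower bound for range minima and trees

We first show that if few probes go to cells of intermediate load, a coarse histogram of the stored set can be approximated from little information. We then show that the sets arising from random trees admit no such approximation, at any scale.

### 3.1 A coupling

A set $S=S(M)\subseteq\mathcal U$ is *$t$-certified* if every $x\in\mathcal U$ has a family of *certificates* with two properties:

- Each certificate assigns values to at most $t$ cells.
- A memory in the support of $M$ agrees with exactly one certificate of $x$ if $x\in S$, and with none otherwise.

For example, the accepting paths of a membership query form such a family.

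For $x\in S$, let $C_x$ be the set of cells in its satisfied certificate. The *load* of a cell $c$ is $|\{x\in S:c\in C_x\}|$. Let $P(D,D')$ be the total load of the cells whose load lies in $(D,D']$. All of these depend on $M$.

Given a partition of $\mathcal U$ into parts $F$, let $N(S)$ be the histogram with entries $N_F=|S\cap F|$.

**Lemma 4.** *Let $M$ have deficiency at most $\rho$, with $w$ an integer and $s\le2^w$. Let $S$ be $t$-certified. For every partition and all $0<D<D'$, there is a random set $S'$, jointly distributed with $S$, such that*
$$I(S;S')\le(t+1)\left(\rho+1+\frac{3wt\,\mathbb E|S|}{D'}\right),\tag{2}$$
$$\mathbb E\|N(S)-N(S')\|_1\le4\,\mathbb EP(D,D')+6t\sqrt D\;\mathbb E\sum_F\sqrt{N_F}.\tag{3}$$

*Proof.* Call a cell *light*, *middle* or *heavy* if its load is at most $D$, in $(D,D']$, or above $D'$, respectively. Let $Z$ list the addresses and contents of the heavy cells. There are at most $t|S|/D'$ of them, so $H(Z)\le1+3wt\,\mathbb E|S|/D'$.

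Take a random colouring $\chi$ with $K=t+1$ colours, and set $M^0=M$. For $k=1,\dots,K$, draw $M^k$ from the law of $M$ conditioned on having the same $Z$, and the same contents outside $G_k$, as $M^{k-1}$. Given $\chi$, every $M^k$ has the law of $M$. In particular, each $M^k$ is independent of $\chi$. Put $S'=S(M^K)$.

*Information.* Fix $\chi$. The class $G_k$ changes only in step $k$. So the chain rule and (1) give
$$H(M^K\mid M^0)=\sum_kH(M_{G_k}\mid M_{-G_k},Z)\ge sw-K(\rho+H(Z)).$$
Since $H(M^K)\le sw$ and $M^0$ is independent of $\chi$,
$$I(S;S')\le I(M^0;M^K\mid\chi)\le K(\rho+H(Z)).$$
This proves (2).

*Distance.* For a colour class $G$, put $\xi_c=(1+1/t)\mathbf 1[c\notin G]$. These variables are independent and have mean 1. Define the Horvitz–Thompson estimator
$$\widehat N_F(M,G)=\sum_{x\in S\cap F}\ \prod_{c\in C_x\text{ not heavy}}\xi_c .$$
It is a function of $(G,Z,M_{-G})$, because a certificate contributes only if each of its cells is heavy or outside $G$. Hence
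$$\widehat N(M^{k-1},G_k)=\widehat N(M^k,G_k).\tag{4}$$

Fix $M$ and let $G$ be random. Write the term of $x$ as $X_xY_x$, the products over its light cells and its middle cells. If $C_x$ has $j$ middle cells, independence gives
$$\mathbb E|X_xY_x-X_x|=\mathbb E|Y_x-1|=2\Pr[Y_x=0]\le2j/K.$$
If $C_x$ and $C_{x'}$ share $j\le t$ light cells, then
$$\operatorname{Cov}(X_x,X_{x'})=(1+1/t)^j-1\le2j/t.$$
For fixed $x$, these overlaps sum to at most $tD$. So $\sum_{x\in S\cap F}X_x$ has mean $N_F$ and variance at most $2DN_F$. Therefore
$$\mathbb E_G\|\widehat N-N\|_1\le\frac{2P(D,D')}K+\sum_F\sqrt{2DN_F}.$$
Apply this to both sides of (4) and sum over $k$. Since $2\sqrt2K\le6t$, we obtain (3). ∎

### 3.2 Renewal sets

Fix a positive integer random variable $\Gamma$ and constants $c_1,c_2>0$ with
$$c_1g^{-1/2}\le\Pr[\Gamma\ge g]\le c_2g^{-1/2}\qquad(g=1,2,\dots).\tag{5}$$
A *renewal set* is $\{0,\Gamma_1,\Gamma_1+\Gamma_2,\dots\}$, where the $\Gamma_i$ are independent copies of $\Gamma$. Let $R_\ell$ count its points in $[0,\ell)$. We have $R_\ell\le k$ exactly when $\Gamma_1+\dots+\Gamma_k\ge\ell$. Hence
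$$\Pr[R_\ell>k]\le\left(1-\frac{c_1}{\sqrt\ell}\right)^k,\qquad
\Pr[R_\ell\le k]\le\frac{k\,\mathbb E\min(\Gamma,\ell)}\ell\le\frac{2c_2k}{\sqrt\ell}.\tag{6}$$

Let $\mathcal U=[d]\times\{0,\dots,B-1\}$. Let $Q$ be the law of a subset whose $d$ rows are independent renewal sets, truncated at $B$. For $m^2$ dividing $B$, partition each row into intervals of length $m^2$, and put
$$\Phi(S)=|S|+m\,|\{F:N_F>0\}|.$$

**Lemma 5.** *There are $\alpha,\theta,m_0>0$, depending only on $c_1,c_2$, such that for $m\ge m_0$ and every fixed vector $y$,*
$$\mathbb E_Q\exp\left(\frac\theta m\bigl(\alpha\Phi(S)-\|N(S)-y\|_1\bigr)\right)\le2^d.$$

*Proof.* By (6), $R_\ell/m$ has an exponential upper tail, uniformly over $\ell\le2m^2$.

Suppose $m^2\le\ell\le2m^2$ and $m$ is large. By (6), the events $R_\ell>m/(4c_2)$ and $R_\ell\le m/(8c_2)$ both have probability $\Omega(1)$. Thus $\mathbb E\min(|R_\ell-v|,m)=\Omega(m)$, uniformly over real $v$. For a small constant $\alpha\le1$, the variable
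$$X=\frac{\alpha(R_\ell+2m)-\min(|R_\ell-v|,m)}m$$
therefore has mean at most a negative constant. It also has uniformly exponential tails. Taylor expansion gives $\mathbb Ee^{\theta X}\le1$ for all sufficiently small $\theta>0$. Choose $\theta$ so that also $\mathbb Ee^{\theta(R_\ell+2m)/m}\le2$ for all $\ell\le2m^2$.

Scan a row from left to right. Let $x$ be the first unprocessed point, and let $F$ be its interval. If $F$ is not the last interval, process it together with the next interval $F^+$. Given the past and $x$, the count $N_F+N_{F^+}$ is distributed as $R_\ell$ for some $\ell\in[m^2,2m^2]$. Taking $v=y_F+y_{F^+}$ shows that these two intervals contribute a factor with conditional expectation at most 1.

Skipped intervals are empty and contribute factors at most 1. A last interval processed alone contributes conditional expectation at most 2. So each row contributes at most 2, and the rows are independent. ∎

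### 3.3 Renewal sets in random trees

**Lemma 6.** *Let $dB\le n$. A data structure for any of the seven problems, on a uniform input, has a $t$-certified set $S\subseteq\mathcal U$ whose law is pointwise at most $O(n^{3/2})\,Q$. The gap law satisfies (5) with absolute constants.*

*Proof.* Let $T$ be the first time a simple random walk reaches $-1$. It is classical that $\Pr[T\ge g]=\Theta(g^{-1/2})$. So both $T$ and $(T+1)/2$ satisfy (5).

Let $e_i$ be the depth of node $i$, and write $e_i=e_{i-1}+1-X_i$ with $X_i\ge0$. Under the *reference law*, the $X_i$ are independent and $\Pr[X_i=k]=2^{-k-1}$. The sequence of any tree has reference probability at least $4^{-n}$. So the uniform law on trees is at most $4^n/C_n=O(n^{3/2})$ times the reference law.

Take $d$ disjoint blocks of $B$ consecutive nodes among $1,\dots,n$. Each block gives one row of $S$.

*Parent and RMQ.* Let $a$ be the first node of a block. Its row consists of the nodes $x$ with $e_x=\min_{a\le i\le x}e_i$. Equivalently, $\operatorname{parent}(x)<a$. For the array $A[i]=ne_i-i$, this is also equivalent to $\operatorname{rmq}(a,x)=x$. So one query decides membership.

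To find the reference gap law, expand each $X_i$ into $X_i$ down-steps followed by one up-step. This gives a simple random walk, and a gap $g$ corresponds to first passage to $-1$ at time $2g-1$.

*The other tree queries.* Let $a$ be the last node of a block, and scan backwards. The row consists of $a$ and its ancestors in the block. These are the strict record minima of the backward walk, whose steps are $X_i-1$. Expanding $X_i$ into $X_i$ up-steps and one down-step again gives the gap law $(T+1)/2$.

One ancestor, LCA or subtree-size query decides membership. For level ancestor, the certificates of $x$ are all executions of queries $(a,k)$ that return $x$. At most one $k$ returns $x$.

*Match.* Take uniformly random strings as the reference law, and use blocks of $B$ positions. If $a$ is the last position of a block, the row consists of $a$ and the positions $x<a$ with $\operatorname{match}(x)\ge a$. Read backwards, it has gap law $T$.

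In every case the rows depend on disjoint sets of independent reference variables. ∎

In the RMQ case, the answers for $A[i]=ne_i-i$ determine all parents. These arrays therefore realize each of the $C_n$ possible answer tables exactly once.

### 3.4 Proof of Theorem 1(a)

We may assume $t\le w$ and $r\le n$, so $s\le2^w$. Put $d=\lceil r\rceil+w^2$ and $W=w^4$. Let $L$ be the largest integer with $dW^{4L}\le n$. Then $n<dW^{4L+4}$, so it suffices to prove $L=O(t)$.

Assume $L\ge1$ and apply Lemma 6 with $B=W^{4L}$. By (6) and a Chernoff bound, $|S|=\Omega(d\sqrt B)$ except with $Q$-probability $e^{-\Omega(d)}$. Since $d\ge\log^2n$, we get $\mathbb E|S|=\Omega(d\sqrt B)$ under the true law.

Fix $j\in[L]$ and put $m=W^{2j-1}$. Then $md=O(\mathbb E|S|/W)$. Apply Lemma 4 with intervals of length $m^2$, $D=m/W$ and $D'=mW$.

We use the variational inequality $\mathbb E_\nu f\le \mathrm{KL}(\nu\|Q)+\ln\mathbb E_Qe^f$. Let $\nu$ be the law of $S$ given $S'$, and take $f$ from Lemma 5 with $y=N(S')$. The average of $\mathrm{KL}(\nu\|Q)$ is at most $I(S;S')+O(\log n)$. Hence
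$$\alpha\,\mathbb E\Phi\le\mathbb E\|N(S)-N(S')\|_1+O\bigl(m(I(S;S')+d)\bigr).$$
By (2), the last term is $O(tmd+wt^2\mathbb E|S|/W)=O(\mathbb E|S|/w)$. Since $2\sqrt{mN_F}\le N_F+m\mathbf 1[N_F>0]$, the last term of (3) is at most $3t\,\mathbb E\Phi/\sqrt W\le3\,\mathbb E\Phi/w$. Therefore
$$\mathbb EP(W^{2j-2},W^{2j})\ge\frac\alpha8\,\mathbb E|S|.$$
These $L$ load ranges are disjoint, and the total load is at most $t|S|$. Hence $L\le8t/\alpha$. ∎

## 4. The matching data structure

We use Pătraşcu's spill-over representation [10]. As in Yu's rank structure [16], we obtain wide nodes by decomposing their possible contents into product sets. Here the product sets are the leaves of a shallow decision tree, which lets us handle minima and searches too.

### 4.1 Primitives

View parentheses as a $\pm1$ walk with heights $h(0)=0,h(1),\dots$. We support four primitives:

1. Return $h(i)$.
2. Find the $i$-th up-step.
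3. Find the last minimum of $h$ in a range.
4. Find the first position after $i$, or the last before $i$, with height at most $x$.

Match and the five tree queries reduce to $O(1)$ primitives [9, §3].

For RMQ, use the tree given by the correspondence after Lemma 6. The answer is the last node of minimum depth among $a,\dots,b$. Let $o_i$ be the position just before the $i$-th up-step. The last minimum of $h$ on $[o_a,o_b]$ occurs at some $o_i$, and this $i=(o_i+h(o_i))/2+1$ is the answer.

For the rest of this section put
$$b=\lceil(\log n)^{1/4}\rceil,\qquad y=2\lceil10\log n\rceil,\qquad Y=2^y.$$
Note that $(\log n)^{O(b)}=n^{o(1)}$.

We also use *blind tries* [1]. For $O(b)$ keys of $O(\log n)$ bits, record the shape, branching positions and leaf names of their compacted binary trie. This takes $O(b\log\log n)$ bits and determines the order of the keys. To rank a number among them, follow its bits to a leaf, read that one key, and find the first bit where the two differ.

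### 4.2 Encoding a walk

The *label* of a walk of length $\ell$ is $\lambda=(\Delta,\mu)=(h(\ell),\min h)$.

**Proposition 7.** *For each even $\ell\in[y,2n]$ there are integers $\kappa_\ell(\lambda)\ge0$, zero on labels that do not occur, with*
$$\sum_\lambda\kappa_\ell(\lambda)\le(1+n^{-10})Y$$
*and the following property. Every walk with label $\lambda$ can be encoded by a spill $z\in[0,\kappa_\ell(\lambda))$ and a body of $\ell-y$ bits. Given $\lambda$ and $z$, each primitive takes $O(1+\log_b\ell)$ probes to the body.*

*Proof.* Let $p_\ell$ be the label distribution of a uniformly random walk. Any encoding as stated is injective for each label, so $\kappa_\ell\ge Yp_\ell$. The bound on the sum then gives
$$0\le\kappa_\ell(\lambda)-Yp_\ell(\lambda)\le Yn^{-10}.\tag{7}$$

For even $\Delta$ and $\mu\le\min(0,\Delta)$, the reflection principle gives
$$p_\ell(\Delta,\mu)=g(\Delta-2\mu)-g(\Delta-2\mu+2),\qquad
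g(x)=\frac1\pi\int_{-\pi/2}^{\pi/2}\cos^\ell\theta\,\cos(x\theta)\,d\theta .$$
Since $\cos\theta\le e^{-\theta^2/2}$ on this range, the first and second differences of $g$ are $O(\ell^{-1})$ and $O(\ell^{-3/2})$. So on this set of labels,
$$p_\ell=O(1/\ell),\qquad p_\ell\text{ is }O(\ell^{-3/2})\text{-Lipschitz}.\tag{8}$$

The construction is recursive. If $\ell<2y$, enumerate the walks of each label and set $\kappa_\ell=\lceil Yp_\ell\rceil$. Otherwise split the walk into $k=\min(b,\lfloor\ell/y\rfloor)$ children. Their lengths $\ell_j\ge y$ are even and differ by at most 2.

We prove by induction that
$$\sum_\lambda\kappa_\ell(\lambda)\le Y(1+n^{-12})^\tau,\tag{9}$$
where $\tau\le2n$ is the number of nodes in the recursion tree. This implies the stated bound. It holds at leaves, since there are only $O(n^2)$ labels.

At an internal node, let $h_j$, $m_j$ and $z_j$ be the final height, minimum height and spill of child $j$. Heights are measured from the start of the node, so $h_0=0$. The label of child $j$ is $\lambda_j=(h_j-h_{j-1},\,m_j-h_{j-1})$.

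Call a tuple $(h_j,m_j,z_j)_{j\le k}$ *valid* if $0\le z_j<\kappa_{\ell_j}(\lambda_j)$ for every $j$. By induction, the number $V$ of valid tuples is at most $Y^k(1+n^{-12})^{\tau-1}$.

We encode a valid tuple so that $O(1)$ probes suffice to retrieve any coordinate. The same number of probes will determine the order of, or rank a number in, either of the lists
$$(h_0,\dots,h_k,m_1,\dots,m_k),\qquad(h_j+\ell_1+\dots+\ell_j)_{0\le j\le k}.\tag{10}$$
The second list contains twice the prefix counts of up-steps. With these operations, each primitive follows $O(1)$ root-to-leaf paths at $O(1)$ probes per node.

**Step 1: a wasteful record.** Put $u=\sqrt{\ell/k}$. Call a child label *wild* if one of its coordinates exceeds $u\log n$ in absolute value. By reflection and Hoeffding's inequality, a wild label has probability $n^{-\omega(1)}$. By (7), its spill range is at most $2Yn^{-10}$.

For each possible set $J$ of wild children, define a record with fixed binary fields.

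- For $j\in J$, store $h_j$ and $m_j$ in $\log n+O(1)$ bits each. Store $z_j$ in $y-10\log n+O(1)$ bits.
- For $j\notin J$, store $h_j$ and $m_j$ as offsets from $h_i$, where $i$ is the last element of $J\cup\{0\}$ before $j$. The offsets lie in a range of length $U=\Theta(bu\log n)$. Store $z_j$ in a range of length $v=\Theta(Y/u^2)$, which suffices by (7) and (8).

Take $U$ and $v$ to be powers of two. Each $h_j$ is even, so we omit its last bit. Since $U^2v=Y(\log n)^{O(1)}$, the number of records for $J$ is at most
$$Y^kn^{-8|J|+o(1)}.\tag{11}$$

**Step 2: testing a record.** For $|J|\le1$, we build a decision tree on the bits of a record. It accepts exactly the valid tuples with wild set $J$. It reads each field from its most significant bit, so each coordinate is confined to a known interval. We analyse it on a uniformly random record.

If $J=\{j\}$, first read $h_{j-1},h_j,m_j,z_j$ in full and check that child $j$ is wild and valid. The remaining coordinates are now independent and uniform on known ranges. Each procedure below starts from this state and ignores the bits read by the others.

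*Sorting.* Treat each list in (10) as follows. While two keys have intersecting intervals that are not both single points, read another bit of the key with the longer interval. At the end, any two intervals are disjoint or are the same single point.

If $d_x\ge1$ bits of a key $x$ are read, then $x$ has a *partner* key within distance $4U2^{-d_x}$. There are $n^{o(1)}$ choices of all the numbers $d_x$ and all the partners. Fix one choice. A random bipartition shows that some set of keys carries at least a quarter of $\sum d_x$ and has all its partners outside the set.

Condition on the keys outside this set. Each key inside it is independently close enough to its partner with probability $O(2^{-d_x})$. So sorting reads more than $a$ bits with probability at most $n^{o(1)}2^{-a/4}$.

*Validity.* Reject if the order shows that some $m_j>\min(h_{j-1},h_j)$. Otherwise, for each $j\notin J$, test whether $z_j<\kappa'(\lambda_j)$. Here $\kappa'$ equals $\kappa_{\ell_j}$, except that it is zero on wild labels. Thus $|\kappa'-Yp_{\ell_j}|\le Yn^{-10}$.

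In each round of this test, read one more bit of each of $h_{j-1},h_j,m_j,z_j$ that has bits left. Stop when all completions with $m_j\le\min(h_{j-1},h_j)$ give the same outcome. By (8), after $d$ rounds $\kappa'$ varies over these completions by $O(YU2^{-d}/u^3+Yn^{-10})$. So the test remains undecided only if
$$|z_j-\kappa'(\lambda_j)|\le v\bigl(2^{-d}(\log n)^{O(1)}+n^{-8}\bigr).$$
There are at most $21\log n$ rounds. Given all the heights and minima, this event therefore has probability at most $2^{-d/3}(\log n)^{O(1)}$, independently over $j$. Take a union bound over the $n^{o(1)}$ vectors of round counts. The tests use more than $a$ rounds in total with probability at most $n^{o(1)}2^{-a/3}$.

Finally, read $h_k$ and the smallest $m_j$ in full. This determines the label of the node.

*Cut off* the decision tree at depth $C\log n$. For a large constant $C$, at most an $n^{-16}$ fraction of the records are cut off. For $|J|\ge2$, cut off at the root. By (11), at most $Y^kn^{-16+o(1)}$ records are cut off in total.

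**Step 3: headers and payloads.** The *header* of a valid tuple consists of $J$ and the leaf reached by its record. Its *payload* consists of the unread bits. The unread part of each field is contiguous, so given the header, any coordinate can be retrieved with $O(1)$ probes.

An accepting leaf determines the label and the order of both lists. Ranking a number then requires reading at most one key. At a cut-off leaf, add the label and blind tries for both lists to the header. This splits the leaf into at most $n^{2+o(1)}$ headers.

Let $L(\eta)$ be the payload length of a header $\eta$. Accepted records represent distinct valid tuples, so
$$\sum_\eta2^{L(\eta)}\le V+Y^kn^{-14+o(1)}.$$
There are at most $n^{C'}$ headers, for a constant $C'$. Pad every payload shorter than $ky-\lceil(C'+14)\log n\rceil$ bits to that length. The sum remains at most $V+Y^kn^{-13}$.

**Step 4: packing.** For each label, list its headers by nonincreasing $L(\eta)$. Give them consecutive ranges of $2^{L(\eta)}$ integers, starting at 0. Each range starts at a multiple of its length. A tuple thus becomes an integer whose low $L(\eta)$ bits are its payload.

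The body consists of the low $(k-1)y$ bits of this integer, followed by the children's bodies. Its length is $\ell-y$. The spill is the quotient of the integer by $Y^{k-1}$. Because of the padding, the label, the spill and the top $O(\log n)$ of those $(k-1)y$ bits determine the header.

Rounding costs at most 1 per label, so
$$\sum_\lambda\kappa_\ell(\lambda)\le V/Y^{k-1}+Yn^{-13}+O(n^2).$$
This proves (9). ∎

### 4.3 Proof of Theorem 1(b)

Suppose first that $r\le\sqrt n$. Apply Proposition 7 to the whole balanced string, whose label is $(0,0)$. By (7), the number of spill–body pairs is at most $C_n+4^nn^{-10}\le2C_n$. So the redundancy is at most 2, and the time is $O(\log n/\log\log n)$.

For $r>\sqrt n$, cut the string into pieces of even length $\Theta(\ell)$, where $\ell$ is a large constant times $(n/r)\log^2n$. Encode each piece by Proposition 7, and store its label, spill and starting height explicitly. It remains to find the relevant pieces using $O(\log^2n)$ further bits per piece. A sparse table handles range minima over whole pieces.

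A sorted list of distinct integers with consecutive gaps $O(\ell)$ can be searched with $O(1+\log_b\ell)$ probes, using $O(1)$ words per key. To do so, use buckets of width $\ell$, each containing a $b$-ary search tree of blind tries. Applied to the prefix counts of up-steps, this handles primitive 2.

For primitive 4, store such a list of the successive record minima in every dyadic interval of pieces. For each piece, also store the running minima over the $O(\log n)$ dyadic intervals that partition the later pieces, in a $b$-ary search tree of constant height. One search finds the dyadic interval and a second finds the piece. Backward search is symmetric.

The redundancy is $O((n/\ell)\log^2n)\le r$. The time is $O(1+\log_b\ell)=O(1+\log(n/r)/\log\log n)$. ∎

## 5. Lower bounds for permutations

Let $f=(f_1,\dots,f_n)$ be decision trees of depth at most $t$, defined on all of $\Sigma^s$, with outputs in $[n]$. Query algorithms can be put in this form by truncating them and using a default output.

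The idea is as follows. If changing one cell turns a permutation into another permutation, it only rearranges the outputs of the trees that read that cell. So a cell with few readers carries little information.

**Proposition 8.** *Suppose $M$ has deficiency at most $\rho$ and $\pi=f(M)$ is always a permutation. For every integer $A\ge1$,*
$$H(\pi)\le nt\log(4At)+\frac{2wn}A+2t(At+w)\rho.\tag{12}$$

*Proof.* Let $a$ be an independent uniform symbol. Let $M^{c\leftarrow a}$ be $M$ with cell $c$ replaced by $a$.

**Step 1: few changes create a collision.** We claim that
$$\sum_c\Pr[f(M^{c\leftarrow a})\text{ is not a permutation}]\le2t\rho.\tag{13}$$
The argument is that of the satisfiability coding lemma of Paturi, Pudlák and Zane [12].

Reveal the cells in an independent, uniformly random order. Let $\phi_c$ be the fraction of symbols that are impossible for $c$, given the cells revealed before it. The chain rule gives
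$$H(M)\le\sum_c\mathbb E[w+\log(1-\phi_c)].$$
Hence $\sum_c\mathbb E\phi_c\le\rho$.

If $f(M^{c\leftarrow a})$ is not a permutation, two trees have the same output. Together they read at most $2t$ cells, including $c$. With probability at least $1/(2t)$, the cell $c$ is revealed last among these. In that case $a$ is impossible for $c$. This proves (13).

**Step 2: erasure must lose information.** Take a random $K$-colouring. For each fixed colouring, the chain rule gives
$$\sum_kH(M_{G_k}\mid M_{-G_k},\pi)\le H(M\mid\pi)\le sw-H(\pi).$$
By (1), $\sum_kH(M_{G_k}\mid M_{-G_k})\ge sw-K\rho$. The difference of these two sums is $\sum_kH(\pi\mid M_{-G_k})$. Averaging over colourings, and writing $G$ for one colour class, we get
$$H(\pi)\le K\rho+K\,H(\pi\mid G,M_{-G}).\tag{14}$$

**Step 3: erasure loses little.** Let $R_c$ be the set of trees that read $c$ on $M$. Call a cell $c\in G$ with $R_c\ne\emptyset$ *cheap* if it satisfies all of the following, and *expensive* otherwise:

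1. $|R_c|\le D$.
2. $f(M^{c\leftarrow a})$ is a permutation.
3. No tree in $R_c$ reads a cell of $G\setminus\{c\}$, on either $M$ or $M^{c\leftarrow a}$.

Since $\sum_c|R_c|\le nt$, the expected number of cells failing condition 1 is at most $nt/(DK)$. By (13), the expected number failing condition 2 is at most $2t\rho/K$. The expected number failing condition 3 is at most $\mathbb E\sum_c2t|R_c|/K^2\le2nt^2/K^2$.

We describe $\pi$ to a decoder who knows $G$, $M_{-G}$ and $a$. The decoder runs the trees in order. When it meets a new erased cell $c$, it receives one bit saying whether $c$ is cheap. If $c$ is expensive, it also receives $M_c$.

If $c$ is cheap, the decoder can compute $R_c$: by condition 3, these are exactly the trees whose first erased cell is $c$. Condition 3 also lets it run these trees on $M^{c\leftarrow a}$. By condition 2, their outputs form the set $\pi(R_c)$, because all other trees keep their outputs. The decoder receives the bijection $R_c\to\pi(R_c)$ in at most $1+|R_c|\log D$ bits. These trees are then finished.

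This code is prefix-free given the side information. Each erased cell costs at most $|R_c|\log(4D)$ bits, plus $w$ bits if it is expensive. Since $a$ is independent of $(M,G)$,
$$K\,H(\pi\mid G,M_{-G})\le nt\log(4D)+w\left(\frac{nt}D+2t\rho+\frac{2nt^2}K\right).$$
Take $D=At$ and $K=2At^2$, and substitute into (14). ∎

**Proof of Theorems 2 and 3(a).** Suppose $H(\pi)\ge\log n!-\rho$. Choose a constant $A$ with $2w/A\le(\delta/2)\log n$. For $t\le(1-\delta)\log n/\log\log n$ we have $4At\le\log n$. So the first term of (12) is at most $(1-\delta)n\log n$. It follows that
$$(\delta/2-o(1))\,n\log n\le O(t\log n)\,\rho,$$
and hence $\rho=\Omega(n/t)$.

For Theorem 2, store a uniform permutation and take $\rho=r+w$.

For Theorem 3(a), the trees mention only finitely many cells, so we may take $s$ finite. Let $P$ be the output law, and let its distance from uniform be $1-\varepsilon$ with $\varepsilon>0$. Draw a permutation $\pi$ with probability $\min(P(\pi),1/n!)/\varepsilon$. Then draw $M$ uniformly from $f^{-1}(\pi)$.

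Every memory has probability at most $|\Sigma|^{-s}/\varepsilon$, and every permutation has probability at most $1/(\varepsilon n!)$. So the hypotheses hold with $\rho=\log(1/\varepsilon)$. Therefore $\varepsilon\le2^{-\Omega(n/t)}$. ∎

## 6. An optimal permutation sampler

We prove Theorem 3(b) with a randomly wired network, as in [3], but with large switches.

Let $q=\lfloor\sqrt{\log n}\rfloor$. Partition $[n]$ into $m=\lfloor n/q\rfloor$ blocks of size $q$ or $q+1$. Let $\mathcal H\le S_n$ be the subgroup preserving every block. Put $\gamma=\log q/\log n$ and $L=\lceil36/\gamma\rceil=O(\log n/\log\log n)$. For fixed permutations $\sigma_1,\dots,\sigma_L$, consider
$$\pi=g_1\sigma_1\cdots g_L\sigma_L,$$
where the $g_i$ are independent and uniform in $\mathcal H$.

Since $(q+1)!\le n$, four random cells generate a permutation of one block with error at most $n^{-3}$. So each $\pi(i)$ takes $4L$ probes, and the total rounding error is $o(1/n)$. It remains to choose the $\sigma_i$.

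For a partition $\lambda$ of $n$, let $\varphi_\lambda$ be the corresponding irreducible unitary representation, of dimension $d_\lambda$. Let $\Pi_\lambda$ project onto its $\mathcal H$-fixed vectors, and put $\beta_\lambda=\operatorname{tr}\Pi_\lambda/d_\lambda$. The Fourier transform of the law of $\pi$ is $\prod_{i=1}^L\Pi_\lambda\varphi_\lambda(\sigma_i)$.

Choose the $\sigma_i$ independently and uniformly. Schur's lemma gives $\mathbb E\,\varphi_\lambda(\sigma)\Pi_\lambda\varphi_\lambda(\sigma)^*=\beta_\lambda\mathrm{Id}$. So the expected squared Hilbert–Schmidt norm of the transform is $d_\lambda\beta_\lambda^L$. By the Diaconis–Shahshahani upper bound lemma [4, Ch. 3], the distance $\mathrm{TV}$ from uniform satisfies
$$4\,\mathbb E\,\mathrm{TV}^2\le\sum_{\lambda\ne(n)}d_\lambda^2\beta_\lambda^L.\tag{15}$$

Write $x_i=\lambda_i/n$ and $E_\lambda=\prod_{i\ge2}x_i^{-\lambda_i}$.

**Claim.** $\beta_\lambda\le E_\lambda^{-\gamma/4}$.

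*Proof.* By Young's rule, $\operatorname{tr}\Pi_\lambda$ counts the semistandard tableaux of shape $\lambda$ whose entry multiplicities are the block sizes. We may assume that $\lambda$ has at most $m$ rows, since otherwise this count is zero.

We use two formulas [13, §7.21], where $h_{ij}$ denotes a hook length. First, $d_\lambda=n!/\prod h_{ij}$. Second, the number of semistandard tableaux with entries at most $m$ is $\prod(m+j-i)/h_{ij}$. They give
$$\beta_\lambda\le\frac1{n!}\prod_i m(m+1)\cdots(m+\lambda_i-1).\tag{16}$$

With the multiplicities fixed, a tableau is determined by its rows below the first. The hooks in the first row have product at most $\lambda_1!\,2^{n-\lambda_1}$, because each hook length is at most $(\text{arm}+1)2^{\text{leg}}$. Also $n!/\lambda_1!\ge(n/e)^{n-\lambda_1}$. Applying the second formula to the lower rows therefore gives
$$\beta_\lambda\le\prod_{i\ge2}\bigl(2e(1/q+x_i)\bigr)^{\lambda_i}.\tag{17}$$

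For $1/n\le x\le1/100$ and $q\ge100$,
$$2e(1/q+x)\le\max(1/q,x)^{1/4}\le x^{\gamma/4}.$$
So (17) proves the claim when $x_2\le1/100$.

Otherwise use (16) with $n!\ge(n/e)^n$. A row with $x_i\le1/100$ contributes at most $(e(1/q+x_i))^{\lambda_i}\le x_i^{\gamma\lambda_i/4}$. Each of the at most 100 other rows contributes at most
$$\lambda_i!\binom{n+m}m(e/n)^{\lambda_i}\le x_i^{\lambda_i}e^{o(n)}.$$
The factors $e^{o(n)}$ are absorbed by $x_2^{\lambda_2/2}\le2^{-n/200}$. ∎

For $i\ge2$ we have $x_i\le1/2$. Hence
$$d_\lambda\le\frac{n!}{\prod_i\lambda_i!}\le\prod_{i\ge2}(e/x_i)^{\lambda_i}\le E_\lambda^3.$$
By the claim and the choice of $L$, each term of (15) is at most $E_\lambda^{-3}$.

Every factor $(n/\lambda_i)^{\lambda_i}$ of $E_\lambda$ is at least $n$, and at most $n^k$ partitions have $k+1$ rows. So (15) is at most $\sum_{k\ge1}n^{-2k}=O(n^{-2})$. Some choice of the $\sigma_i$ therefore gives distance $O(1/n)$. ∎

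## 7. What remains open

Our upper bounds use the free computation of the cell-probe model. We do not give a word-RAM implementation of Theorem 1(b), or explicit wirings for Theorem 3(b).

Theorem 2 gives the optimal redundancy for constant time, and the optimal time at the redundancy of [8]. For growing $t=o(\log n/\log\log n)$, the optimal redundancy lies between $\Omega(n/t)$ and $O(n)$, and we do not determine it.
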